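# RATIONAL MODELS FOR BRANCHED COVERINGS WITH INFINITE CRITICAL ORBITS

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove realisation theorems of Thurston type for branched coverings of the sphere which have attracting cycles, and whose remaining critical points may have infinite orbits in the Julia set. When those points are non-recurrent, we give a necessary and sufficient topological condition for an expanding covering to be conjugate to a rational map. When the covering has a puzzle whose boundary meets the Julia set only in preimages of finitely many cycles, we obtain a conjugacy without any restriction on recurrence. It follows that every centre in the main molecule of the Mandelbrot set can be mated geometrically with every Yoccoz polynomial outside the conjugate limb.

## Introduction

In **[R1]** and **[R2]**, Rees describes rational maps of degree two with a periodic critical point by means of combinatorial models. The step from a model to a rational map is made by Thurston's theorem **[D-H]**. It is therefore available only for *critically finite* coverings $g$, those for which
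$$X(g)=\{g^n(c): c\text{ critical},\ n>0\}$$
is finite. The introduction of **[R2]** raises the prospect of extending the models to infinite critical orbits. This requires a substitute for Thurston's theorem, and the purpose of this paper is to supply one, in every degree.

Thurston's theorem has been extended to infinite critical orbits which converge to attracting cycles (**[C-T]**, **[Z-J]**). Our concern is with orbits which remain in the Julia set, and may be recurrent. For polynomials there is Kiwi's realisation of laminations **[K1]**, which relies on the basin of infinity. For rational maps, the main test has been the construction of matings. These are known to exist for suitable critically finite pairs (**[R1]**, **[TL]**, **[S]**), geometrically finite pairs **[H-T]** and Siegel pairs **[Y-Z]**. Aspenberg and Yampolsky **[A-Y]** mated $z^2-1$ with non-renormalisable polynomials, using puzzles in the parameter plane; see also **[Du]**. No parameter puzzle is used here.

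Our hypothesis, *thinness*, is a form of Cannon's combinatorial modulus **[C]**. It is modelled on D. Thurston's positive criterion **[Th]** for critically finite maps, and on Haïssinsky's theorem **[H]** on groups with planar boundary of conformal dimension less than two. The setting is close to that of **[H-P]**, but iterates are not required to have bounded local degree. Chapter 3 has a critically finite precedent in Park's work **[P]** on invariant graphs of zero entropy.

The results do not complete Rees's programme. They say nothing about coverings without attracting cycles. We also do not know whether every expanding degree two covering satisfying 1.1 is thin, and matings with a primitive polynomial, such as the aeroplane, are not settled here.

The chapters are as follows.

*Chapter 1: Expanding Coverings and Thinness.* We give the definitions, and approximate an expanding covering by critically finite ones.

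*Chapter 2: The Realisation Theorem.* Thinness gives a bound on moduli which is uniform over the approximations. This shows both that they are equivalent to rational maps and that these maps have a limit. We deduce the Nonrecurrent Characterisation Theorem (2.9).

*Chapter 3: The Skeleton Theorem.* A covering with a suitable puzzle is automatically expanding and thin, and is conjugate to a rational map even when its critical points are recurrent.

*Chapter 4: The Mating Theorem.* We apply Chapter 3 to matings, first in every degree and then in degree two.

## Chapter 1. Expanding Coverings and Thinness

### 1.1. Standing assumptions

Let $f:S^2\to S^2$ be an orientation-preserving branched covering of degree $d\ge2$. Distances are spherical. Let $A$ be the union of the periodic orbits which contain critical points, let $F$ be the set of points whose orbits tend to $A$, and let $J=S^2\setminus F$. We assume the following throughout.

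a) $A\ne\emptyset$, and near each point of $A$ the first return map is conjugate, preserving orientation, to $z\mapsto z^k$ for some $k\geq 2$.

b) Every critical point in $F$ has a finite orbit.

c) $J$ is connected, and $f^{-1}A\ne A$.

By definition, no critical point in $J$ is periodic. Fix a coordinate as in a) at one point of each cycle. Pulling back makes $F$ a Riemann surface on which $f$ is holomorphic. The set $A_\infty=\bigcup_n f^{-n}A$ is infinite, and accumulates only on $J$.

We call $f$ *expanding* if there is $\delta_0>0$ such that every nondegenerate continuum in $J$ has a forward image of diameter $>\delta_0$. A *pullback of depth $n$* of a set $B$ is a component of $f^{-n}B$.

### 1.2

**Shrinking Lemma.** *Let $f$ be expanding. There is $\delta_1>0$ such that the diameters of the pullbacks of depth $n$ of the discs $B(y,\delta_1)$, $y\in J$, tend to $0$ uniformly as $n\to\infty$.*

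*Proof.* Choose an open $O\supset J$ with $f^{-1}\overline O\subset O$ and $\bigcap f^{-n}\overline O=J$. For each $\varepsilon>0$ there is $n(\varepsilon)$ with the following property: if $Y\subset f^{-n(\varepsilon)}\overline O$ is a continuum of diameter $\ge\varepsilon$, then $\operatorname{diam}f^jY>\delta_0$ for some $1\le j\le n(\varepsilon)$. Otherwise, a Hausdorff limit of counterexamples would contradict expansion.

Put $n_0=n(\delta_0)$. Since $f$ is finite-to-one, there is $\delta_1$ such that $\operatorname{diam}f^jY>2\delta_1$ whenever $j\le n_0$ and $Y$ is a continuum of diameter $\ge\delta_0$. We may assume that $O$ contains the $\delta_1$-neighbourhood of $J$.

Suppose that $Y$ is a continuum of diameter $\ge\varepsilon$, with $f^nY\subset B(y,\delta_1)$ and $n\ge n(\varepsilon)$. There is a largest $j\le n$ with $\operatorname{diam}f^jY\ge\delta_0$, and maximality gives $n-j<n_0$. Then $\operatorname{diam}f^nY>2\delta_1$, a contradiction. ∎

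It follows that, by taking $\delta$ small, we can make *all* pullbacks of the discs $B(y,\delta)$ as small as we please. We call $\delta\le\delta_1$ *small* if $\delta<\operatorname{dist}(A,J)$ and these pullbacks have diameter less than half the least distance between distinct critical values. Each then contains at most one critical value, so by induction all are discs.

### 1.3. Rings and fences

A *$\delta$-ring of depth $k$* is a pair $(X,V)$, with $X$ compact, $V$ open and $X\subset V$, such that the image under $f^k$ of every path in $\overline V$ from $X$ to $\partial V$ has diameter $\ge\delta$. Its *body* is $V\setminus X$. It has *degree at most $D$* if $f^k$ is at most $D$-to-one on some neighbourhood of $\overline V$. A path *crosses* the ring if it meets both $X$ and $S^2\setminus V$.

A *fence* is a finite set of rings with disjoint bodies, with weights $w_i\ge0$ and degrees $D_i$. The depths need not be equal. The *cost* of the fence is $\sum D_iw_i^2$. It *stops* a path if the rings crossed by the path have total weight $\ge1$.

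**Definition.** The covering $f$ is *thin* if there is $\delta>0$ with the following property. For all $\varepsilon,\eta>0$, there are a compact set $K\subset F$ and finitely many fences of $\delta$-rings, of total cost $<\eta$, such that every path of diameter $\ge\varepsilon$ meets $K$ or is stopped by one of the fences.

Thinness and expansion are invariant under topological conjugacy.

### 1.4. Tame points

Let $f$ be expanding and let $\delta$ be small. For $x\in J$, write $U_k(x,t)$ for the pullback of depth $k$ of $B(f^kx,t)$ which contains $x$. Call $x$ *tame* if its $\omega$-limit set contains no recurrent critical point.

**Lemma.** (i) *Suppose that $f^k|U_k(x,\delta)$ has degree $\le D$ for all $k$. Given a neighbourhood $O$ of $x$ and an integer $l\geq 1$, there are a connected open neighbourhood $O'$ of $x$ and a fence of $\delta/4$-rings, of cost $\le D/l$, which stops every path from $O'$ to $S^2\setminus O$.*

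(ii) *If $x$ is tame, the hypothesis of* (i) *holds for some $\delta$ and $D$.*

*Proof.* (i) The pair $(\overline{U_k(x,\delta/4)},U_k(x,\delta/2))$ is a $\delta/4$-ring of degree at most $D$. By 1.2, we can choose $l$ of these rings nested inside $O$. Give each the weight $1/l$, and take $O'$ inside the innermost one.

(ii) This is a familiar argument, due to Mañé. Choose $\varepsilon>0$ and $i_0$ so that, for $i\ge i_0$, the point $f^ix$ is at distance $>\varepsilon$ from the recurrent critical points in $J$ and from all critical points in $F$. We also require each non-recurrent critical point in $J$ to be at distance $>\varepsilon$ from its forward orbit.

Choose $\delta$ so that all pullbacks have diameter $<\varepsilon$. Then each critical point lies in at most one of the discs $f^iU_k(x,\delta)$, $i_0\le i<k$. So the degree is at most $d^{\,i_0+2d-2}$. ∎

### 1.5. Critically finite approximations

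An *$r$-approximation* to $f$ is a covering $g=\psi\circ f$ with the following properties.

1. $\psi$ is an orientation-preserving homeomorphism, supported within $r$ of $J$ and moving no point by more than $r$.
2. $X(g)\subset A_\infty$, and every critical orbit of $g$ ends in $A$.

**Lemma.** *If $f$ is expanding, then $F$ is dense, and $r$-approximations exist for all $r>0$.*

*Proof.* Choose $e\in A_\infty\setminus A$ within $\delta_1$ of $J$. As $J$ is connected, there is $L$ such that every point of $J$ is joined to $e$ by at most $L$ steps, each of length $<\delta_1$ and starting in $J$. Given $x\in J$, lift such a chain from $f^nx$ to one starting at $x$. By 1.2, the set $f^{-n}(e)$ comes arbitrarily close to every point of $J$ when $n$ is large. Thus $F$ is dense.

Fix a large $n$. For each critical value $v\in J$, choose a nearby $a_v\in f^{-n}(e)$. These points are distinct, and all take the same time to reach $A$. So none of them lies in the finite set $E$ consisting of the points $f^j(a_v)$, $j\ge1$, and the critical orbits in $F$. Join each $v$ to $a_v$ by a short arc avoiding $E$. Take $\psi$ supported in disjoint neighbourhoods of these arcs, also avoiding $E$, with $\psi(v)=a_v$. ∎

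## Chapter 2. The Realisation Theorem

### 2.1

The object of this chapter is the following result.

**The Realisation Theorem.** *Let $f$ be expanding and thin. There are a rational map $R$ of degree $d$ and a continuous surjection $\pi:\overline{\mathbf C}\to S^2$, with connected fibres, such that*
$$\pi\circ R=f\circ\pi .$$
*The fibre $\pi^{-1}(x)$ is a single point whenever $x\in F$ or $x$ is tame. The map $\pi^{-1}$ is conformal on $F$.*

### 2.2. Outline of proof

We pull back a conformal structure under an approximation $g$, and measure the modulus of the family of all paths of definite diameter. Thinness bounds this modulus by a constant plus half of its earlier values (2.4). The resulting bound is independent of $g$ and of the initial structure. Independence of the structure excludes Thurston obstructions (2.6). Independence of $g$ allows us to pass to the limit (2.7).

### 2.3. Moduli

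The modulus of a path family in $\overline{\mathbf C}$ is the infimum of the areas of conformal metrics in which all its paths have length $\ge1$. Let $\Gamma_\varepsilon$ be the family of all paths in $S^2$ of diameter $\ge\varepsilon$.

Let $g$ be an $r$-approximation. Let $h_0:S^2\to\overline{\mathbf C}$ be any orientation-preserving homeomorphism which is conformal near $A$. By uniformisation there are homeomorphisms $h_m$ such that each $h_{m-1}\circ g\circ h_m^{-1}$ is rational. Put
$$W_m(\varepsilon)=\operatorname{mod}(h_m\Gamma_\varepsilon).$$
This is finite, since the paths in $h_m\Gamma_\varepsilon$ have diameters bounded below.

**Lemma.** *Fix a fence of $\delta$-rings, of cost $\eta$ and with depths $\le k_0$. If $r$ is small enough and $m\ge k_0$, the images under $h_m$ of the paths stopped by the fence have modulus at most*
$$\eta\,\max_{m-k_0\le i\le m}W_i(\delta/2).$$

*Proof.* Consider one ring $(X,V)$, of depth $k$ and degree $D$. For small $r$, the map $g^k$ is uniformly close to $f^k$. Hence it sends every path in $\overline V$ from $X$ to $\partial V$ into $\Gamma_{\delta/2}$.

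Also $g^k$ is at most $D$-to-one on $V$. Indeed, over a sufficiently small disc, the pullbacks under $f^k$ which meet $\overline V$ have total degree $\le D$. Their topological degrees over a smaller disc are unchanged by a small perturbation, and finitely many such smaller discs cover the sphere.

Take a metric admissible for $h_{m-k}\Gamma_{\delta/2}$. Pull it back by the rational map $h_{m-k}g^kh_m^{-1}$, and restrict it to $h_m(V\setminus X)$. Every crossing path now has length $\ge1$, and the area has been multiplied by at most $D$. Multiply the metric for each ring by its weight, and add. The supports are disjoint, so the estimate follows. ∎

### 2.4

**Modulus Proposition.** *Let $f$ be expanding and thin. For every $\varepsilon>0$ there are $B(\varepsilon)$ and $r(\varepsilon)>0$ such that*
$$\limsup_{m\to\infty}W_m(\varepsilon)\le B(\varepsilon)$$
*for every $r$-approximation with $r\le r(\varepsilon)$, and every $h_0$.*

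*Proof.* Let $\delta$ be as in the definition of thinness. Since $W_m(\varepsilon)$ increases as $\varepsilon$ decreases, we may assume $\varepsilon\le\delta/2$. Choose $K$ and the fences for this $\varepsilon$ and for $\eta=1/2$. Let $k_0$ be the greatest depth of a ring.

Choose $0<t<\varepsilon/2$ so that the $t$-neighbourhood $K'$ of $K$ is relatively compact in $F$. A path in $\Gamma_\varepsilon$ which meets $K$ contains a path in $\overline{K'}$ from $K$ to $\partial K'$. Such paths have a finite modulus $B_0$ in the Riemann surface $F$.

For small $r$, we have $g=f$ along the forward orbit of a neighbourhood of $\overline{K'}$. Hence $h_m$ is conformal on that neighbourhood for all large $m$. By subadditivity of modulus and 2.3,
$$W_m(\varepsilon)\le B_0+\tfrac12\max_{m-k_0\le i\le m}W_i(\varepsilon)$$
for all large $m$. Any such term which is at least as large as all its predecessors is at most $2B_0$. So the sequence is bounded. Its upper limit $L$ satisfies $L\le B_0+L/2$, and we take $B(\varepsilon)=2B_0$. ∎

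### 2.5

A simple loop in $S^2\setminus X(g)$ is *essential* if each side contains at least two points of $X(g)$.

**Lemma.** *There is $\varepsilon_0>0$ such that the following holds for all $r$-approximations $g$ with $r$ small enough. If an essential loop $\gamma$ has an essential lift under $g^n$ for every $n$, then $\operatorname{diam}\gamma\ge\varepsilon_0$.*

*Proof.* Fix a small $\delta$. Choose $N$ so that pullbacks of depth $N$ of the discs $B(y,\delta)$ have diameter $<\delta/2$. For small $r$ and $j\le N$, each component of $g^{-j}B(y,\delta/2)$ lies in a component of $f^{-j}B(y,\delta)$. For $j=N$, it therefore lies in another disc $B(y',\delta/2)$ with $y'\in J$. By induction, all pullbacks of $B(y,\delta/2)$ under $g$ are so small that they contain at most one critical value of $g$.

Only finitely many points of $A_\infty$ are at distance $\ge\delta/4$ from $J$. Choose $\varepsilon_0$ much smaller than $\delta$ and the distances between these points. If $\operatorname{diam}\gamma<\varepsilon_0$, the small disc $\Delta$ bounded by $\gamma$ contains two points of $A_\infty$, and so lies in some $B(y,\delta/2)$. All components of $g^{-n}\Delta$ are then discs.

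For large $n$ we have $g^nX(g)\subset A$, whereas $\Delta\cap A=\emptyset$. So these discs miss $X(g)$, and no lift of $\gamma$ under $g^n$ is essential. ∎

### 2.6. The approximations are equivalent to rational maps

We use Thurston's theorem **[D-H]** in the following form. Suppose that $g$ is critically finite, has a periodic critical point, and is not equivalent to a rational map. Then there are disjoint, non-isotopic essential loops $\gamma_i$ for which the matrix
$$M_{ij}=\sum \frac1{\deg(g|\gamma')}$$
is irreducible, with leading eigenvalue $\ge1$. The sum is over components $\gamma'$ of $g^{-1}\gamma_j$ isotopic to $\gamma_i$.

Suppose that this occurs for an $r$-approximation, with $r\le r(\varepsilon_0)$ small enough for 2.5. Let $u$ be a positive leading eigenvector. Given $T>0$, choose $h_0$ so that disjoint annuli around the $\gamma_i$ have moduli $\ge Tu_i$. This requires no change near $A$.

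Lifting an annulus with degree $k$ divides its modulus by $k$. So, for the structure $h_m$, there are disjoint annuli in the class of $\gamma_i$ with total modulus at least
$$T(M^mu)_i\ge Tu_i.$$
By irreducibility and 2.5, every simple loop in this class has diameter $\ge\varepsilon_0$. Hence $W_m(\varepsilon_0)\ge Tu_i$ for all $m$. For large $T$ this contradicts 2.4.

Thus $g$ is equivalent to a rational map $R_g$. We also use the semiconjugacy construction of Rees (**[R1]**, 4.1; see **[S]**, **[C-P-T]**). For a critically finite $g$ which is equivalent to $R_g$ and has the local form 1.1 a), it provides homeomorphisms $h_m$ with the following properties:

- $h_0$ is conformal near $A$;
- $h_m\circ g=R_g\circ h_{m+1}$;
- $h_{m+1}=h_m$ on $g^{-m}X(g)$;
- the sequence $h_m$ converges uniformly.

### 2.7. Passage to the limit

Take $r_j$-approximations $g_j$, with $r_j\to0$ fast enough for 2.6 and with $r_j\le r(1/i)$ for $i\le j$. Let $R_j$ be the corresponding rational maps. Fix three points $a_1,a_2,a_3\in A_\infty$. For large $j$ we can normalise $R_j$ so that $h_m$ sends these points to $0,1,\infty$ for all large $m$.

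Choose $m_j$ large, and put $H_j=h_{m_j}$ and $H_j'=h_{m_j+1}$ for the map $g_j$. We can arrange the following.

1. $H_j$ and $H'_j$ are uniformly within $1/j$ of each other.
2. Near any given compact subset of $F$, $H_j$ is conformal for all large $j$.
3. For each $\varepsilon>0$ there is $B'(\varepsilon)$ such that, for all large $j$, we have $W_m(\varepsilon)\le B'(\varepsilon)$ whenever $m_j-j\le m\le m_j$.

*The maps $\pi_j=H_j^{-1}$ are equicontinuous.* If not, then along a subsequence there are round discs $\Delta_j$, with radii tending to $0$, whose images under $\pi_j$ have diameter $\ge\varepsilon>0$. Consider the concentric circles outside $\Delta_j$, up to a fixed small radius. The image of each separates $\pi_j\Delta_j$ from two of the $a_i$, so these images have diameters bounded below. The modulus of the family of circles tends to infinity, contradicting 3.

Pass to a subsequence with $\pi_j\to\pi$ uniformly. As a uniform limit of homeomorphisms of the sphere, $\pi$ is onto and has connected fibres. By 1 and equicontinuity, $\pi_j'=(H'_j)^{-1}$ also tends to $\pi$. We have
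$$\pi_j\circ R_j=g_j\circ\pi_j' .$$

*The maps $R_j$ do not degenerate.* Otherwise, along a subsequence, there is a point $p$ such that every $w$, with at most one exception, has preimages under $R_j$ tending to $p$. The displayed equation then gives $\pi(w)=f(\pi(p))$ for all such $w$, which is impossible.

So a subsequence of the $R_j$ converges to a rational map $R$ of degree $d$, and $\pi\circ R=f\circ\pi$.

### 2.8. End of proof of the Realisation Theorem

Let $x$ be tame or lie in $F$. Let $O$ be a small disc about $x$, containing at most one $a_i$. For every $\eta>0$, there is a connected open neighbourhood $O'$ of $x$ such that the paths from $H_j(O')$ to $H_j(S^2\setminus O)$ have modulus $<\eta$ for all large $j$. For $x\in F$ this follows from 2.7.2. For tame $x$ it follows from 1.4, 2.3 and 2.7.3.

The continuum $H_j(S^2\setminus O)$ contains two of $0,1,\infty$. Two continua of definite diameter are joined by a path family of definite modulus. So $\operatorname{diam}H_j(O')$ is small when $\eta$ is small. Since $\pi^{-1}(x)\subset H_j(O')$ for large $j$, this fibre is a point.

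It follows that $H_j\to\pi^{-1}$ locally uniformly on $F$. By 2.7.2, $\pi^{-1}$ is conformal there. ∎

### 2.9

**The Nonrecurrent Characterisation Theorem.** *Let $f$ be expanding, with no recurrent critical point in $J$. Then $f$ is topologically conjugate to a rational map if and only if it is thin.*

*Proof.* All points of $J$ are tame. So if $f$ is thin, the map $\pi$ of 2.1 is a homeomorphism.

For the converse, we may assume that $f$ is rational. Expansion excludes Fatou components outside $F$. Thus $J$ is the Julia set, there are no parabolic cycles, and $f$ is semi-hyperbolic. We use two standard consequences of the degree bounds and distortion estimates for such maps **[C-J-Y]**. First, $J$ has zero area. Second, there are $\delta,c,D>0$ such that, for each $x\in J$ and all small $t$, some $\delta$-ring of degree $\le D$ satisfies
$$B(x,ct)\subset X\subset V\subset B(x,t).$$

Given $\varepsilon$, take $t$ much smaller than $\varepsilon$. Choose such a ring at each point of a maximal $ct/2$-separated subset of $J$. Since $J$ has zero area, the number of rings is $o(t^{-2})$. They can be divided into $Q$ classes, each consisting of disjoint rings, where $Q$ depends only on $c$. Give every ring the weight $2Qt/\varepsilon$. We obtain $Q$ fences, whose total cost tends to $0$ with $t$.

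Let $K$ be the set of points at distance $\ge ct/2$ from $J$. A path of diameter $\ge\varepsilon$ which misses $K$ is covered by the sets $X$. So it meets, and hence crosses, at least $\varepsilon/2t$ rings. One of the $Q$ fences stops it. ∎

## Chapter 3. The Skeleton Theorem

### 3.1

In this chapter we assume only 1.1. A *skeleton* for $f$ is a compact, locally connected set $Z\subset S^2$ with the following properties. We write $Z_n=f^{-n}Z$ and $\Lambda=Z\cap J$.

a) $f(Z)\subset Z$.

b) Every point of $\Lambda$ is eventually mapped into one finite, forward invariant set $\Pi$.

c) No orbit of a critical point in $J$ meets $Z$.

d) The diameters of the components of $S^2\setminus Z_n$ tend uniformly to $0$.

The set $\Lambda$ is countable, but may be infinite.

**The Skeleton Theorem.** *A covering which has a skeleton is topologically conjugate to a rational map, by a conjugacy which is conformal on $F$.*

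We show that $f$ is expanding (3.2) and thin (3.3), so that 2.1 applies. The fibres over points which are not tame are treated in 3.4–3.6.

### 3.2

**Lemma.** *$f$ is expanding.*

*Proof.* The compact set $\Lambda$ contains no critical point. Choose $\delta_0$ so that $f$ is injective on every set of diameter $\le\delta_0$ which meets $\Lambda$, and so that distinct points of $\Pi$ are more than $\delta_0$ apart.

By d), every nondegenerate continuum in $J$ meets some $f^{-n}\Lambda$. Suppose that all forward images of such a continuum $Y$ have diameter $\le\delta_0$. Replacing $Y$ by an image, we may assume that it meets $\Lambda$. Then every iterate of $f$ is injective on $Y$.

Now $Y$ contains two disjoint nondegenerate continua, and hence two distinct points of $\bigcup f^{-n}\Lambda$. Some iterate sends these to distinct points of $\Pi$, a contradiction. ∎

### 3.3

**Lemma.** *$f$ is thin.*

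*Proof.* Fix $\delta$ so small that no pullback of a disc $B(y,\delta)$ contains both a point of $\Lambda$ and a critical point. For $x\in f^{-n}\Lambda$, the degree of $f^k|U_k(x,\delta)$ is then at most $d^n$ for all $k$.

Given $\varepsilon$ and $\eta$, choose $n$ so that every path of diameter $\ge\varepsilon$ meets $Z_n$. Enumerate the countable compact set $Z_n\cap J$ as $x_1,x_2,\dots$. By 1.4 (i), there are an open neighbourhood $O_i$ of $x_i$ and a fence of $\delta/4$-rings, of cost $<2^{-i}\eta$, which stops every path of diameter $\ge\varepsilon$ meeting $O_i$.

Finitely many $O_i$ cover $Z_n\cap J$. Use their fences, and let $K\subset F$ be the part of $Z_n$ outside these $O_i$. ∎

### 3.4

Let $R$ and $\pi$ be given by 2.1. Every point of $\bigcup Z_n$ is tame or lies in $F$, so the fibre over it is a point. We must also treat points whose orbits accumulate at a recurrent critical point $c\in J$.

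**Lemma.** *There is a Jordan disc $V\ni c$, with boundary in some $Z_n$, having the following properties.*

(i) *$f^j(\partial V)\cap\overline V=\emptyset$ for all $j\ge1$.*

(ii) *The pullbacks of $V$ are Jordan discs. Distinct pullbacks of the same depth have disjoint closures, and the diameters tend to $0$ with the depth.*

*Proof.* For large $L$, the component of $S^2\setminus Z_L$ containing $c$ is arbitrarily small. As $Z_L$ is compact and locally connected, the boundary of this component contains a Jordan curve surrounding $c$ (**[W]**, Chapter VI). Let $\Delta$ be the small disc which the curve bounds.

We may assume that $\overline\Delta$ misses $Z$ and the finitely many postcritical points in $F$, and lies in $B(c,\delta)$ for a small $\delta$. By 3.1 c), $\partial\Delta$ contains no postcritical point. Hence (ii) holds for $\Delta$, and for each of its pullbacks.

For infinitely many $k$ we have $f^kc\in\Delta$. Let $V$ be the corresponding pullback containing $c$. Then
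$$\partial V\subset Z_{k+L},\qquad \overline V\cap Z_k=\emptyset .$$
This proves (i) for $j\ge L$. Since $c$ is not periodic and $\operatorname{diam}V\to0$ as $k\to\infty$, (i) also holds for $1\le j<L$ when $k$ is large. ∎

### 3.5. Box mappings

A *complex box mapping* is a holomorphic map $\Phi:\mathcal U\to\mathcal V$, with $\mathcal U\subset\mathcal V$ open, satisfying the following conditions.

1. $\Phi$ has finitely many critical points.
2. $\mathcal V$ is a finite union of Jordan discs with disjoint closures.
3. Each component of $\mathcal V$ either is a component of $\mathcal U$, or meets $\mathcal U$ in Jordan discs which are compactly contained in it and have disjoint closures.
4. Each component of $\mathcal U$ is mapped properly onto a component of $\mathcal V$.

If the orbit of $z$ stays in $\mathcal U$, its *box fibre* is the intersection of the components of the sets $\Phi^{-n}\mathcal V$ which contain $z$.

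We use a theorem of Drach and Schleicher (**[D-S]**, Theorem C), which builds on **[K-vS]**. For any such $z$, at least one of the following holds.

(T) The box fibre of $z$ is $\{z\}$.

(R) An iterate of $z$ lies in a periodic box fibre containing a critical point. This is the renormalisable case.

(CB) The orbit of $z$ tends to $\partial\mathcal U$.

(NE) An iterate of $z$ lies in a component of $\mathcal U$ which is mapped onto itself by an iterate of $\Phi$.

### 3.6. Proof of the Skeleton Theorem

Let the orbit of $x$ accumulate at the recurrent critical point $c\in J$, and take $V$ from 3.4. Since $R$ is finite-to-one and the fibres of $\pi$ are connected, it suffices to treat a forward image of $x$. So assume that $x\in V$.

If $V'$ is $V$ or one of its pullbacks, then $\pi$ is injective over $\partial V'$. Preimages under $\pi$ of connected sets are connected. Hence $\pi^{-1}V'$ is a Jordan disc. These discs are exactly the pullbacks under $R$ of $\widetilde V=\pi^{-1}V$.

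By 3.4 (i) and (ii), the domains of first entry to $\widetilde V$ have disjoint closures. The domains of first return to $\widetilde V$ also have disjoint closures, and are compactly contained in $\widetilde V$.

Let $\mathcal V$ be the union of $\widetilde V$ and those first entry domains which contain critical points of $R$. Let $\Phi:\mathcal U\to\mathcal V$ be the first return map of $R$ to $\mathcal V$. Each component of $\mathcal V$ other than $\widetilde V$ is a component of $\mathcal U$, and every critical point of $\Phi$ is a critical point of $R$. Thus $\Phi$ is a complex box mapping. As pullbacks of $V$ shrink, its box fibres are fibres of $\pi$.

Take $z\in\pi^{-1}(x)$. Its orbit returns to $\widetilde V$ infinitely often. We exclude all alternatives but (T).

Case (NE) contradicts the shrinking of pullbacks.

Since $c$ is recurrent, it lies in a first return domain of $V$. So $\pi^{-1}(c)$ has a compact neighbourhood in $\mathcal U$. The orbit of $z$ visits this neighbourhood infinitely often, which excludes (CB).

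In case (R), some periodic point $y\in J$ has a critical point of $R$ in its fibre. Suppose that $y$ is not critical for $f$, and take a small disc $O\ni y$ which is mapped homeomorphically onto a component-preimage image $f(O)$. The proper map $R:\pi^{-1}O\to\pi^{-1}f(O)$ has degree one, as we see by counting preimages over a point of the dense set $F$. This is a contradiction. So $y$ is a periodic critical point in $J$, which is impossible.

Hence $\pi^{-1}(x)$ is a point. Together with 2.1, this shows that $\pi$ is a homeomorphism. ∎

## Chapter 4. The Mating Theorem

### 4.1. Definitions

Let $s$ and $q$ be monic polynomials of degree $d$, with connected and locally connected filled Julia sets $K(s)$ and $K(q)$. Compactify their planes by circles at infinity, and glue these to form a sphere $\Sigma$, joining the ray of $s$ at angle $-\theta$ to the ray of $q$ at angle $\theta$.

A *ray class* is a maximal connected chain of these joined rays. We regard it as a graph whose vertices are the landing points. Let $\varpi$ be the map collapsing each ray class to a point. The map induced by $s$ and $q$ on $\varpi(\Sigma)$ is the *topological mating*. The pair has a *geometric mating* if this map is conjugate to a rational map, conformally on the interiors of $K(s)$ and $K(q)$.

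We consider the following conditions.

**(S)** The polynomial $s$ is critically finite and hyperbolic, and is not conjugate to $z^d$. Every point at which two or more of its rays land is an iterated preimage of one of finitely many cycles.

**(Q)** The set $K(q)$ is connected and locally connected, with empty interior. There is a finite invariant set $\Theta$ of periodic angles such that the puzzle pieces into which $K(q)$ is cut by the rays with $d^n\theta\in\Theta$ have diameters tending uniformly to $0$.

In degree two, (S) holds for the centres in the *main molecule*: those reached from $z^2$ by a finite, nonempty sequence of satellite bifurcations. By Yoccoz's theorem **[Hu]**, (Q) holds for a quadratic polynomial with connected Julia set if all its cycles are repelling and it is not infinitely renormalisable. We call these *Yoccoz polynomials*. For the corresponding result in higher degree, see **[K-vS]**.

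**The Mating Theorem.** *Let $s$ satisfy* (S). *Let $q$ satisfy* (Q) *and have no preperiodic critical point. Then the pair has a geometric mating if and only if no periodic ray class contains a closed loop.*

A class containing a periodic ray is finite, since all its rays have the same period. If such a class contains a loop, its image is a cut point of $\varpi(\Sigma)$. So the condition is necessary. We now assume it, and construct a skeleton.

### 4.2

**Lemma.** *The space $\varpi(\Sigma)$ is a sphere, and the topological mating $f$ satisfies 1.1.*

*Proof.* Call a class *special* if it contains a point of $K(s)$ at which two or more rays land. Any other class is a star centred in $K(q)$, and is finite by **[K2]**.

By (S), every special class is eventually mapped onto one of finitely many periodic classes. These are finite trees. The vertices of special classes are preperiodic, so none is critical. The maps between special classes are therefore coverings of graphs. Hence every special class is isomorphic to one of the periodic trees.

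Thus all classes are finite trees, with bounded graph diameter. The relation of lying on a common closed ray is closed, by local connectivity. Its composite a bounded number of times is also closed, so the ray equivalence relation is closed. By Moore's theorem the quotient is a sphere, and the induced map is an orientation-preserving branched covering **[M-P]**.

Its critical points are the images of those of $s$ and $q$, and the latter are not preperiodic. The set $F$ is $\varpi(\operatorname{int}K(s))$, on which we use the conformal structure of $s$. The set $J$ is the image of the equator of $\Sigma$, and is connected. The remaining assertions follow from (S). ∎

### 4.3. Proof of the Mating Theorem

Let $T\subset K(s)$ be the regulated tree spanning the critical orbits of $s$ and the landing points of the rays with angles in $-\Theta$. Here regulated means that $T$ crosses bounded Fatou components along internal rays. Then $s(T)\subset T$. Let $N$ be a forward invariant union of closed discs, bounded by equipotentials, about the points of the critical orbits of $s$. Put
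$$Z=\varpi(T\cup N).$$
This is compact, locally connected and forward invariant.

A point of $T$ in the Julia set of $s$ is either one of the chosen periodic points, or a cut point of $K(s)$. So (S) gives 3.1 b). The ray classes of these points have only preperiodic vertices, which gives 3.1 c).

It remains to prove 3.1 d). Let $G_n\subset\Sigma$ be the union of $s^{-n}(T\cup N)$ and the closed joined rays with $d^n\theta\in\Theta$. Then $\varpi(G_n)\subset Z_n$. The preimage under $\varpi$ of a component of $S^2\setminus Z_n$ is connected, so it lies in one component $Y$ of $\Sigma\setminus G_n$.

The set $s^{-n}(T\cup N)$ is connected, does not separate the plane, and meets every one of these rays. So $G_n$ cuts the hemisphere of $s$ into sectors, each meeting the equator in a single arc. Consequently $Y$ consists of one puzzle region of $q$, together with the sectors attached along its equatorial arcs.

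Each sector is a univalent pullback under $s^n$ of one of the finitely many sectors for $n=0$. These have locally connected boundaries, and their closures miss the postcritical set of $s$. Since $s$ is hyperbolic, the parts of the closed sectors in $K(s)$ have diameters tending uniformly to $0$. By (Q), the same holds for the part of $\overline Y$ in $K(q)$.

The map $\varpi$ collapses rays. So $\varpi(Y)$ is covered by the images of these small sets, and the image of each sector meets the image of the puzzle piece. By uniform continuity, $\operatorname{diam}\varpi(Y)\to0$ uniformly.

Thus $Z$ is a skeleton, and the Skeleton Theorem gives the geometric mating. ∎

### 4.4. Degree two

**Corollary.** *Let $s$ be a centre in the main molecule, and let $q$ be any Yoccoz polynomial. Then $s$ and $q$ have a geometric mating if and only if they do not lie in conjugate limbs of the Mandelbrot set.*

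*Proof.* If the limbs are conjugate, at least two rays join the two $\alpha$ fixed points, and they form a loop.

Suppose that the limbs are not conjugate. The theorem of Rees, Tan Lei and Shishikura (**[R1]**, **[TL]**, **[S]**) says that critically finite quadratic polynomials in non-conjugate limbs have a geometric mating. This deals with the case in which the critical point of $q$ is preperiodic. In the remaining case, by the Mating Theorem, we need only exclude a loop in a periodic ray class.

Such a loop involves finitely many nontrivial orbit portraits of $q$. By **[Mi]**, each portrait occurs, for a repelling cycle, exactly at the parameters in an associated wake. These wakes all contain $q$, so they are nested. Let $q'$ be the centre of the hyperbolic component attached at the root of the smallest of them.

Then $q'$ lies in the same limb as $q$, and has all these portraits. So the loop is also present for the pair $s,q'$. This contradicts the existence of their geometric mating. ∎

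## References

**[A-Y]** Aspenberg, M. and Yampolsky, M.: Mating non-renormalizable quadratic polynomials. *Comm. Math. Phys.* 287 (2009).

**[C]** Cannon, J.W.: The combinatorial Riemann mapping theorem. *Acta Math.* 173 (1994).

**[C-J-Y]** Carleson, L., Jones, P.W. and Yoccoz, J.-C.: Julia and John. *Bol. Soc. Brasil. Mat.* 25 (1994).

**[C-P-T]** Cui, G., Peng, W. and Tan Lei: On a theorem of Rees–Shishikura. *Ann. Fac. Sci. Toulouse Math.* 21 (2012).

**[C-T]** Cui, G. and Tan Lei: A characterization of hyperbolic rational maps. *Invent. Math.* 183 (2011).

**[D-H]** Douady, A. and Hubbard, J.H.: A proof of Thurston's topological characterization of rational functions. *Acta Math.* 171 (1993).

**[D-S]** Drach, K. and Schleicher, D.: Rigidity of Newton dynamics. *Adv. Math.* 408 (2022).

**[Du]** Dudko, D.: Matings with laminations. Preprint, 2011.

**[H]** Haïssinsky, P.: Hyperbolic groups with planar boundaries. *Invent. Math.* 201 (2015).

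**[H-P]** Haïssinsky, P. and Pilgrim, K.M.: Coarse expanding conformal dynamics. *Astérisque* 325 (2009).

**[H-T]** Haïssinsky, P. and Tan Lei: Convergence of pinching deformations and matings of geometrically finite polynomials. *Fund. Math.* 181 (2004).

**[Hu]** Hubbard, J.H.: Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz. In *Topological Methods in Modern Mathematics*, 1993.

**[K1]** Kiwi, J.: Real laminations and the topological dynamics of complex polynomials. *Adv. Math.* 184 (2004).

**[K2]** Kiwi, J.: Wandering orbit portraits. *Trans. Amer. Math. Soc.* 354 (2002).

**[K-vS]** Kozlovski, O. and van Strien, S.: Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials. *Proc. London Math. Soc.* 99 (2009).

**[M-P]** Meyer, D. and Petersen, C.L.: On the notions of mating. *Ann. Fac. Sci. Toulouse Math.* 21 (2012).

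**[Mi]** Milnor, J.: Periodic orbits, external rays and the Mandelbrot set: an expository account. *Astérisque* 261 (2000).

**[P]** Park, I.: Levy and Thurston obstructions of finite subdivision rules. *Ergodic Theory Dynam. Systems* 44 (2024).

**[R1]** Rees, M.: A partial description of parameter space of rational maps of degree two: Part I. *Acta Math.* 168 (1992).

**[R2]** Rees, M.: A partial description of the parameter space of rational maps of degree two: Part 2. *Proc. London Math. Soc.* 70 (1995).

**[S]** Shishikura, M.: On a theorem of M. Rees for matings of polynomials. In *The Mandelbrot Set, Theme and Variations*, Cambridge University Press, 2000.

**[TL]** Tan Lei: Matings of quadratic polynomials. *Ergodic Theory Dynam. Systems* 12 (1992).

**[Th]** Thurston, D.P.: A positive characterization of rational maps. *Ann. of Math.* 192 (2020).

**[W]** Whyburn, G.T.: *Analytic Topology.* Amer. Math. Soc. Colloquium Publications 28, 1942.

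**[Y-Z]** Yampolsky, M. and Zakeri, S.: Mating Siegel quadratic polynomials. *J. Amer. Math. Soc.* 14 (2001).

**[Z-J]** Zhang, G. and Jiang, Y.: Combinatorial characterization of sub-hyperbolic rational maps. *Adv. Math.* 221 (2009).
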